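# N=4 VACUA VERSUS GAUGE INVARIANTS

Claude

*Autonomous unpublished manuscript*

## LINEAR HYPERKÄHLER QUOTIENTS, NILPOTENT ORBITS and THE KIRWAN MAP

**Abstract**

We study the cohomology of the hyperkähler quotient of flat space by an arbitrary compact connected group, that is, the topological observables of the σ-model phase of an N=4 gauge theory. For abelian and quiver theories these observables are known to be generated by the gauge invariant polynomials, and the same has been conjectured in general. We show that the conjecture is false, already for free actions of $SU(2)\times U(1)$ and in any prescribed even degree. In particular the Fayet-Iliopoulos terms need not span $H^2$.

We then prove a replacement, valid for every connected gauge group and every matter content: the missing classes are algebraic and are indexed by certain nilpotent orbits of the gauge algebra. This gives a sharp range of degrees in which no class is missing, and a criterion for surjectivity which covers the abelian and quiver theories as well as new families. When the gauge algebra has a single $su(2)$ factor we compute the space of missing classes exactly.

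## 1. Introduction

In this paper we compare the gauge invariants of an N=4 gauge theory with the cohomology of its manifold of classical vacua.

Our motivation comes from the work of Billó and Frè [1]. For abelian gauge groups they found a single phase, a σ-model on a hyperkähler quotient [2] whose momentum map levels are the Fayet-Iliopoulos parameters $(r,s)$. After twisting, these parameters become the couplings that deform the Kähler and complex structures. Each abelian factor supplies an observable of the A-model, namely its vector multiplet scalar, whereas the observables of a topological σ-model are all the cohomology classes of its target.

For a general gauge group, the invariant polynomials in that scalar correspond to characteristic classes on the target. One is thus led to ask: *do these polynomials account for the whole cohomology of the vacuum manifold, and if not, what is missing?*

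This is the Kirwan surjectivity problem for linear hyperkähler quotients. For Kähler quotients the answer is positive [3]. In the hyperkähler case it is positive for tori, by Konno [4], and for framed quivers, by McGerty and Nevins [5]. Davison and Hennecart [6] have recently extended the latter result to all smooth quiver varieties and to BPS cohomology. Counterexamples are known for quotients of curved spaces such as $T^*(SL_n\times\mathbf C^n)$ [7], and of infinite-dimensional spaces. For linear actions surjectivity was conjectured (see [8]), the preprint [9] announced it away from the middle degree, and it is a hypothesis of Kotani's Torelli theorem [10].

Our answer has three parts.

1. Surjectivity fails for linear actions, also below the middle degree (Section 3).
2. For every connected gauge group and every representation, the missing classes come from an explicit finite list of *exceptional* nilpotent orbits (Theorem 1). Tori and quivers have no such orbits.
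3. In semisimple rank one, and for generic Fayet-Iliopoulos parameters, the missing classes form an explicit quotient of a polynomial ring. It vanishes exactly when there is no exceptional orbit (Theorem 2).

In higher rank we obtain generators and upper bounds, but not all the relations. Coefficients are rational unless stated otherwise, and all statements concern the classical vacuum manifold.

Several tools are borrowed. Replacing the equations $\mu=0$ by the single equation $\langle\mu,\xi\rangle=0$ is the Cayley trick, or dimensional reduction [11]. Stratifying $\xi$ by Jordan type is familiar from point counts and purity arguments [12]. The use of a Springer resolution in Section 6 is related to [13, 6]. What we add is the analysis of the quadric attached to each nilpotent orbit.

**DEFINITION of the quotient and of the Kirwan map**

Let $G$ be the complexified gauge group, connected and reductive of dimension $d\geq1$. Let $(V,\omega)$ be the symplectic representation spanned by the hypermultiplet scalars. The holomorphic momentum map $\mu:V\to\mathfrak g^*$ is given by
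$$\langle\mu(v),\xi\rangle=q_\xi(v)=\tfrac12\,\omega(\xi v,v).$$
The quadratic form $q_\xi$ has polar form $\omega(\xi u,v)$ and kernel $V^\xi=\ker\xi$.

We take the real level $r$ to be a character $\chi$ of $G$, and we set $s=0$ until Section 7. For a rational cocharacter $\lambda$, let $V_{\lambda\ge0}$ be the sum of its non-negative weight spaces and $V^\lambda$ its zero weight space. Following [14], $v$ is *semistable* if $\langle\chi,\lambda\rangle\ge0$ whenever $v\in V_{\lambda\geq0}$. It is *stable* if the inequality is strict for all such $\lambda\neq0$. Thus
$$\lambda\ne0,\quad\langle\chi,\lambda\rangle\le0\quad\Longrightarrow\quad V_{\lambda\ge0}\cap V^s=\emptyset .\tag{1}$$

We assume $V^s\neq\emptyset$. Stabilizers on $V^s$ are finite, so $\mu$ is a submersion there. Put
$$Z=\mu^{-1}(0)\cap V^s,\qquad \mathcal M=Z/G .$$
We call $\chi$ *regular* if every semistable point of $\mu^{-1}(0)$ is stable. Then $\mathcal M$ is the hyperkähler quotient at level $(\chi,0)$. This is the case, and indeed $V^{ss}=V^s$, if $\chi$ lies in no proper subspace spanned by weights of $V$. For other $\chi$, the orbifold $\mathcal M$ is the stable part of the quotient.

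The *Kirwan map* is
$$\kappa:H^*_G(\mathrm{pt})\longrightarrow H^*_G(Z)=H^*(\mathcal M).$$
Its image in degree two is spanned by the Fayet-Iliopoulos classes. It takes values in the pure part $PH^*(\mathcal M)=\bigoplus_kW_kH^k(\mathcal M)$, and $\operatorname{coker}\kappa$ will always mean $PH^*(\mathcal M)/\operatorname{im}\kappa$. For regular $\chi$ the pure part is the whole cohomology, by Lemma 1 below.

## 2. The homological set up for families of quadrics

We first recall a standard fact [15].

**Lemma 1.** *Let $X$ be a variety with a $\mathbf C^*$-action and a proper equivariant map to an affine cone which is contracted to its vertex. Then $X$ has the same cohomology as the fibre over the vertex. If $X$ has only quotient singularities, this cohomology is pure.*

The first assertion follows from contraction and proper base change. For the second, the weights of $H^k$ are $\le k$ on the compact fibre and $\geq k$ on $X$. For regular $\chi$ the lemma applies to $\mathcal M\to V/\!/G$, with the action that rescales $V$.

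Let a linear algebraic group $\Gamma$ act on a variety $X$. We write $A^\Gamma(X)$ for the lowest weight part $\bigoplus_kW_{-k}H^{BM,\Gamma}_k(X)$ of equivariant Borel-Moore homology. By Poincaré duality $A^G(Z)=PH^*(\mathcal M)$. We use the following properties [16, 17].

* **(A1)** There are proper push-forwards, smooth pull-backs, Chern classes, and refined Gysin maps $0^!_\sigma$ to the zero locus of a section $\sigma$ of a vector bundle. They satisfy the usual rules of commutation and composition.
* **(A2)** For $X'\subset X$ closed and invariant, $A^\Gamma(X')\to A^\Gamma(X)\to A^\Gamma(X\setminus X')\to0$ is exact.
* **(A3)** Pull-back along an affine bundle is surjective.
* **(A4)** Push-forward along a proper surjection is surjective.
* **(A5)** $A^G(G\times_\Gamma X)=A^\Gamma(X)$. A connected solvable group may be replaced by its maximal torus $T$, and $A^T(\mathrm{pt})=\operatorname{Sym}\mathfrak t^*$, the symmetric algebra on the rational characters.

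Rational equivariant Chow groups have the same properties, so that Section 4 applies to them as well.

Let $\mathbf P$ be the projective space of lines in $\mathfrak g$. Take a subgroup $\Gamma\subset G$, a variety $\Sigma$ with a $\Gamma$-equivariant map to $\mathbf P$, and an invariant open set $U\subset V$. Define
$$Q_\Sigma(U)=\{(v,\sigma)\in U\times\Sigma:\ q_\sigma(v)=0\}.$$
This is the zero locus of a section $q$ of $\mathcal O(1)$. We call *ambient* the classes
$$0^!_q([U]\times\beta),\qquad\beta\in A^\Gamma(\Sigma).$$
By (A2) and (A3), every class on $U\times\Sigma$ has the form $[U]\times\beta$, so its Gysin image is ambient. In particular
$$c_1(\mathcal O(1))\cap\gamma\ \text{ is ambient for every }\gamma\in A^\Gamma(Q_\Sigma(U)),\tag{2}$$
because this class is the Gysin image of the push-forward of $\gamma$ to $U\times\Sigma$.

We set
$$C^\Gamma(\Sigma)=A^\Gamma(Q_\Sigma(V^s))\,/\,\{\text{ambient classes}\}.$$
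Ambient classes are compatible with push-forward and restriction in $\Sigma$. Hence $C^\Gamma$ inherits (A2), (A4) and the changes of group in (A5).

**Lemma 2.** *Let $I\subset V$ be a $\Gamma$-stable subspace on which every $q_\sigma$ vanishes, and let $I^\perp=\{(v,\sigma):\omega(\sigma v,I)=0\}$. Then every class on $Q_\Sigma(U)\setminus I^\perp$ is the restriction of an ambient class. The same holds with $V$ replaced by a $\Gamma$-stable subspace containing $I$.*

*Proof.* By (A2) we may take $U=V$. For $u\in I$ we have $q_\sigma(v+u)=q_\sigma(v)+\omega(\sigma v,u)$. Outside $I^\perp$ this is a non-constant affine function of $u$. So $Q_\Sigma(V)\setminus I^\perp$ is an affine bundle over an open subset of $(V/I)\times\Sigma$, and $q$ cuts it out transversally along the fibres.

By (A2) and (A3), each of its classes is the pull-back of some $\beta\in A^\Gamma(\Sigma)$. By transversality this pull-back is the restriction of $0_q^!([V]\times\beta)$. ∎

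## 3. An $SU(2)\times U(1)$ model with observables that are not gauge polynomials

Take $G=SL_2\times\mathbf C^*$, with $\chi$ the projection to $\mathbf C^*$. Let $V$ consist of doublets $x,y$ of charges $+1,-1$ and of $m\geq2$ neutral doublets $p_1,\dots,p_m$. For even $m$ it is the cotangent space of a representation. Up to normalization, $\mu=0$ reads
$$xy+\sum_ip_i^2=0\ \text{ in }\operatorname{Sym}^2\mathbf C^2,\qquad\det(x,y)=0 .$$
The first equation alone is the classical construction of the minimal nilpotent orbit of $so(m+2)$ [18].

The $SL_2$-invariants are generated by determinants, and those of positive charge are the $\det(x,p_i)$. A point is therefore semistable exactly when one of these is non-zero. We can then fix the gauge $x=\varepsilon_1$, where $\varepsilon_1,\varepsilon_2$ is the standard basis. Write $p=a\,\varepsilon_1+u\,\varepsilon_2$, with $a,u\in\mathbf C^m$ and $u\ne0$. The residual group acts freely, by
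$$(a,u)\longmapsto(t^{-1}a+cu,\ tu),\qquad t\in\mathbf C^*,\ c\in\mathbf C .$$
The equations become $y=-(a\cdot a)\,\varepsilon_1$ and $u\cdot u=a\cdot u=0$.

Hence $[u]$ lies on the smooth quadric $\mathcal Q^{m-2}\subset\mathbf{CP}^{m-1}$. The invariant $(a\bmod u)\otimes u$ lies in $(u^\perp/u)\otimes\mathcal O(-1)$, which is the cotangent space at $[u]$. We conclude that
$$\mathcal M=T^*\mathcal Q^{m-2}.$$

The residual group has maximal torus $\mathbf C^*$, so the image of $\kappa$ is generated by the hyperplane class. For $m=2k+2$, however, $H^{2k}(\mathcal Q^{2k})$ is two-dimensional.

Summarizing, *for every $k\ge0$ there is a smooth hyperkähler quotient of $\mathbf H^{2k+4}$ by a free action of $SU(2)\times U(1)$ on the level set, of complex dimension $4k$, for which $\kappa$ is not surjective in degree $2k$.*

Since the cohomology is even, the circle-equivariant Kirwan map cannot be surjective either. This disproves the conjecture of [8] and, for $k\geq1$, contradicts the statement announced in [9]. The first cases are instructive.

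* For $k=0$ there are two isolated vacua.
* For $k=1$ we get $T^*\mathbf{CP}^1\times T^*\mathbf{CP}^1$. This has $b_2=2$, but the theory has only one Fayet-Iliopoulos triplet.
* For $k=2$ we get $T^*Gr(2,4)$, whose usual $U(2)$ Kirwan map is surjective. Surjectivity thus depends on the gauge theory and not only on its vacuum manifold.

For odd $m$ the map $\kappa$ is surjective over $\mathbf Q$ but not over $\mathbf Z$, because a top-dimensional power of the hyperplane class is twice a point.

## 4. Structure of the observables for an arbitrary gauge group

We use the standard theory of nilpotent orbits [19]. Complete a nilpotent $e\ne0$ to an $sl_2$-triple $(e,h,f)$, and let $S_e$ be a maximal torus of the centralizer of the triple. Let $n_e$ be the rank of $e$ acting on $V$, let $\mathcal O_e$ be its adjoint orbit, and put
$$c_e=\tfrac12n_e-\dim\mathcal O_e .$$

We call $e$ **balanced** if some rational cocharacter $\nu$ commuting with the triple satisfies
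$$\dim V^{h+\nu}=\dim V^e .\tag{3}$$
Such a $\nu$ can be conjugated into $S_e$. The condition resembles that of an even good grading [20], with $V$ in place of the adjoint representation. We call $\mathcal O_e$ **exceptional** if $n_e$ is even and $e$ is not balanced.

The analysis consists of four steps.

*STEP 1: passing from the momentum map to a single quadratic equation.*

Let $E$ be the kernel of $\mathfrak g^*\otimes\mathcal O\to\mathcal O(1)$ on $\mathbf P$. It has rank $d-1$. On $Q_{\mathbf P}(V^s)$ the map $\mu$ is a section of $E$, with zero locus $Z\times\mathbf P$. Define
$$\Phi=\mathrm{pr}_*\circ0^!_{\mu}:\ A^G(Q_{\mathbf P}(V^s))\longrightarrow A^G(Z).$$
This map lowers the complex dimension by $d-1$.

For $\gamma\in A^G(Z)$, the push-forward of $\gamma\times[\mathbf P]$ to $Q_{\mathbf P}(V^s)$ is sent by $\Phi$ to
$$\gamma\int_{\mathbf P}c_{d-1}(E)=(-1)^{d-1}\gamma .$$
So $\Phi$ is surjective.

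The composite $0_\mu^!\,0^!_q$ is the Gysin map of $\mu$ regarded as a section of $\mathfrak g^*\otimes\mathcal O$. That section is transversal, so
$$\Phi\big(0^!_q([V^s]\times\beta)\big)=\kappa\Big(\int_{\mathbf P}\beta\Big).$$
We thus obtain a surjection
$$C^G(\mathbf P)\longrightarrow\operatorname{coker}\kappa .\tag{4}$$

*STEP 2: the non-nilpotent elements do not contribute.*

Take $\lambda\ne0$ with $\langle\chi,\lambda\rangle\le0$, and let $L$ be its centralizer. Let $\Sigma_\lambda\subset\mathbf P(\mathfrak l)$ be the open set of those $[\xi]$ which act invertibly on $V/V^\lambda$ and on $\mathfrak g/\mathfrak l$.

For such $\xi$ the subspace $I=V_{\lambda>0}$ is isotropic, with orthogonal $V_{\lambda\ge0}$. By (1) this orthogonal contains no stable point. Lemma 2 therefore gives
$$C^G(G\times_L\Sigma')=C^L(\Sigma')=0\tag{5}$$
for every locally closed $L$-stable subset $\Sigma'\subset\Sigma_\lambda$.

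The map $j_\lambda:G\times_L\Sigma_\lambda\to\mathbf P$ is étale, since $\operatorname{ad}\xi$ is invertible on $\mathfrak g/\mathfrak l$. Every non-nilpotent $[\xi]$ lies in some $\Sigma_\lambda$. Indeed, let $\xi_s\neq0$ be the semisimple part of $\xi$. Choose a non-trivial cocharacter $\lambda$ of the smallest torus whose Lie algebra contains $\xi_s$, with its sign fixed by $\langle\chi,\lambda\rangle\le0$. Then $V^{\xi_s}\subset V^\lambda$ and $\xi\in\mathfrak g^{\xi_s}\subset\mathfrak l$, which gives the required invertibility.

Let $\mathcal N$ be the nilpotent cone, and let $\Sigma$ be a non-empty closed invariant subset of $\mathbf P\setminus\mathbf P(\mathcal N)$. Some $j_\lambda$ is finite and surjective over a non-empty invariant open subset $\Sigma^\circ\subset\Sigma$. The preimage of $\Sigma^\circ$ has the form $G\times_L\Sigma'$, so $C^G(\Sigma^\circ)=0$ by (5) and (A4). By (A2) and noetherian induction,
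$$C^G(\mathbf P\setminus\mathbf P(\mathcal N))=0 .$$

It follows that $C^G(\mathbf P(\mathcal N))$ surjects onto $\operatorname{coker}\kappa$. Order the finitely many non-zero nilpotent orbits by increasing dimension. By (A2), $\operatorname{coker}\kappa$ acquires a filtration whose successive steps are quotients of
$$C^G(\mathbf P(\mathcal O_e))=C^\Gamma([e]),$$
where $\Gamma$ is the stabilizer of the line $[e]$.

*STEP 3: the contribution of one orbit.*

A maximal torus of $\Gamma$ is $T_e=S_e\cdot h(\mathbf C^*)$. Let $B_\Gamma\supset T_e$ be a Borel subgroup of the identity component of $\Gamma$, and consider the proper map $\pi:\Gamma/B_\Gamma\to\mathrm{pt}$.

By (A4) and (A5), $\pi_*:C^{T_e}([e])\to C^\Gamma([e])$ is surjective. In the other direction, $\pi^*$ preserves codimension and is injective. Indeed $\pi_*(c_{\rm top}\cap\pi^*\gamma)$, with $c_{\rm top}$ the Euler class of the tangent bundle, equals $\gamma$ times the Euler number of $\Gamma/B_\Gamma$, which is positive.

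Choose a $T_e$-stable maximal isotropic subspace $I$ of $q_e$. By Borel's fixed point theorem there is one, denoted $I_e$, which is even $B_\Gamma$-stable. There are two cases.

* If $n_e$ is even, then $I^\perp=I$, and it has codimension $n_e/2$.
* If $n_e$ is odd, then $q_e$ restricts on $I^\perp$ to the square of a linear form with kernel $I$.

In both cases $I^\perp\cap\{q_e=0\}=I$ as a set. By Lemma 2, (A2) and (A3), the module $C^{T_e}([e])$ is generated by $[I]$ over $\operatorname{Sym}\mathfrak t_e^*$.

By (2) the weight of $q_e$ acts as zero on this module. That weight vanishes on $\mathfrak s_e$ but not on $h$. Hence
$$C^{T_e}([e])=\operatorname{Sym}\mathfrak s_e^*\cdot[I].\tag{6}$$

A class of codimension $j$ in $V$, spread over $\mathbf P(\mathcal O_e)$, has dimension $\dim V-j+\dim\mathcal O_e-1$. Its image under $\Phi$ therefore has codimension $j-\dim\mathcal O_e$ in $Z$. For $j=n_e/2$ this is $c_e$.

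Finally, by the surjectivity of $\pi_*$, all classes of $C^\Gamma([e])$ are represented by algebraic cycles supported on $\Gamma\cdot I_e$. Taking closures and applying $\Phi$ gives algebraic cycles supported on $Z\cap\overline{G\cdot I_e}$.

*STEP 4: only the exceptional orbits survive.*

If $n_e$ is odd, then $2[I]=0^!_q[I^\perp]$ is ambient, and (6) vanishes.

Suppose that $e$ is balanced. The Weyl element of the triple conjugates $h-\nu$ to $-(h+\nu)$, so $-\nu$ also satisfies (3). Since $\langle\chi,h\rangle=0$, we may choose the sign of $\nu$ so that $\lambda=h+\nu$ has $\langle\chi,\lambda\rangle\le0$.

The element $e$ has $\lambda$-weight 2, so $V_{\lambda\ge0}$ is isotropic for $q_e$. Its dimension is
$$\tfrac12(\dim V+\dim V^\lambda)=\dim V-\tfrac12n_e ,$$
so it is maximal, and we may take it as $I$. By (1) it contains no stable point, and (6) vanishes again.

Summarizing, we have proved the following.

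**Theorem 1.** *For arbitrary $G$, $V$ and $\chi$, the space $\operatorname{coker}\kappa$ has a finite filtration with one step for each exceptional orbit. The step of $\mathcal O_e$ is spanned by algebraic cycles supported on $(Z\cap\overline{G\cdot I_e})/G$. As a graded vector space it is a subquotient of $\operatorname{Sym}\mathfrak s_e^*$, with $\operatorname{Sym}^j$ placed in degree $2(c_e+j)$. In particular:*

*(a) $PH^*(\mathcal M)$ is concentrated in even degrees and is spanned by algebraic cycles.*

*(b) $\kappa$ maps onto $PH^{2k}(\mathcal M)$ whenever $k<c_e$ for all exceptional orbits.*

*(c) $\kappa$ maps onto $PH^*(\mathcal M)$ if there is no exceptional orbit.*

*The rational Chow ring of $\mathcal M$ has a filtration of the same kind. For regular $\chi$ one has $PH^*(\mathcal M)=H^*(\mathcal M)$.*

The model of Section 3 with $m=2k+2$ has $c_e=k$, so the range in (b) is sharp. For regular $\chi$, part (b) also shows that the Fayet-Iliopoulos classes span $H^2(\mathcal M)$ as soon as every exceptional orbit has $c_e\ge2$.

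## 5. Gauge theories without exceptional orbits

Decompose $V$ into irreducible representations of the triple on which $\nu$ is scalar. Each summand contributes 1 to $\dim V^e$. It contributes 1 to $\dim V^{h+\nu}$ if $h+\nu$ has a zero weight on it. So $e$ is balanced whenever
$$\nu=0\ \text{ on the odd-dimensional summands},\qquad\nu=\pm1\ \text{ on the even-dimensional ones}.\tag{7}$$
Theorem 1(c) now applies to the following theories.

**Abelian theories.** There is no non-zero nilpotent element.

**Quiver theories, framed or not.** Decompose each gauge node under the triple. Let $\nu$ be 1 on the even-dimensional summands, and 0 on the odd-dimensional summands and on the framing. Consider the space of maps between two summands. If their dimensions have the same parity, its constituents are odd-dimensional and $\nu=0$. Otherwise its constituents are even-dimensional and $\nu=\pm1$. Thus (7) holds.

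These two cases recover, over $\mathbf Q$, the surjectivity theorems of [4], [5] and [6, Corollary 1.3]. They also give the corresponding statements for the Chow ring and the pure cohomology of the stable locus at any $\chi$.

**Quiver theories with a gauged flavour torus.** Enlarge the gauge group by any torus of symplectic transformations commuting with it. The nilpotent orbits do not change, and the same $\nu$ works.

**$SU(2)^p\times U(1)^n$ with arbitrary spins.** Let $V=\bigoplus_a(R_a\oplus R_a^*)$, with the $R_a$ irreducible and their charge vectors $w_a$ linearly independent. Each $h$ is a sum of coroots of distinct factors, so its weights on $R_a$ have a common parity $\epsilon_a\in\{0,1\}$. A central $\nu$ with $\langle w_a,\nu\rangle=\epsilon_a$ satisfies (7).

## 6. Identification of the missing observables for a single $su(2)$ factor

In this section $[G,G]$ has rank one and $V^{ss}=V^s$. There is one non-zero nilpotent orbit, of dimension 2. The stabilizer of $[e]$ is a Borel subgroup $B$, with maximal torus $T$, and $S=S_e$ is the connected centre of $G$. Write
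$$V=V^S\oplus\bigoplus_a(R_a\oplus R_a^*),$$
where $R_a$ is irreducible, of dimension $k_a+1$ and charge $w_a\neq0$ in $\mathfrak s^*$.

Let $m$ be the number of even-dimensional irreducible summands of $V^S$. Then $n_e\equiv m \pmod 2$. For odd $m$ the map $\kappa$ is surjective by Theorem 1, so we suppose that $m$ is even.

For a rational cocharacter $\nu$ of $S$ define
$$P^\infty_\nu=\prod_{a:\ \langle w_a,\nu\rangle\ne0}w_a,\qquad P_\nu=\prod_{a:\ \langle w_a,\nu\rangle\notin\{k_a,\,k_a-2,\,\dots,\,-k_a\}}w_a .$$
Let $J\subset\operatorname{Sym}\mathfrak s^*$ be the ideal generated by the $P_\nu^\infty$ with $\nu\ne0$ and, if $m=0$, also by all the $P_\nu$. Only finitely many different products occur.

*STEP 1: $\operatorname{coker}\kappa\cong C^B([e])$.*

Identify $\mathfrak g^*$ with $\mathfrak g$, so that $q_e(v)=0$ means $\mu(v)\in\mathfrak b$. Taking all preimages inside $V^s$, consider
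$$X=V^s/G\ \supset\ X_0=\mu^{-1}(\mathcal N)/G,\qquad Y=\mu^{-1}(\mathfrak b)/B\ \supset\ Y_0=\mu^{-1}(\mathbf Ce)/B .$$
All four spaces are proper over $V/\!/G$, and $X,Y,Y_0$ are orbifolds.

Over the vertex of $V/\!/G$ every invariant of positive degree vanishes, so $\mu(v)$ is nilpotent there. By Lemma 1, therefore, $H^*(X)=H^*(X_0)$ and $H^*(Y)=H^*(Y_0)$, and both are pure. By (A2) and (A3), $H^*(X)$ consists of polynomial classes. Moreover $C^B([e])$ is the quotient of $H^*(Y)$ by the image of $\operatorname{Sym}\mathfrak t^*$.

The proper map $Y_0\to X_0$ is bijective outside $\mathcal M$, because a non-zero nilpotent lies in a unique Borel subalgebra. The preimage of $\mathcal M$ is the divisor $i:D=Z/B\hookrightarrow Y_0$, whose normal bundle is given by the root $\alpha$. By Leray-Hirsch,
$$H^*(D)=H^*(\mathcal M)\oplus\alpha H^*(\mathcal M).$$

Given $y\in H^*(Y_0)$, write $i^*y=\gamma_1+\alpha\gamma_2$. Then $y-i_*\gamma_2$ restricts to $\gamma_1$ on $D$. The Mayer-Vietoris sequence
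$$H^*(X_0)\to H^*(Y_0)\oplus H^*(\mathcal M)\to H^*(D)$$
shows that $y-i_*\gamma_2$ comes from $X_0$, and is therefore polynomial. In addition, $i_*\kappa(p)=\alpha p$ is polynomial for every invariant $p$.

Thus $i_*$ induces a surjection from the degree $k$ part of $\operatorname{coker}\kappa$ onto the degree $k+2$ part of $H^*(Y)/\operatorname{Sym}\mathfrak t^*$. Section 4 gives a surjection in the opposite direction, between the same degrees. The dimensions are finite, so both maps are isomorphisms.

*STEP 2: the full quadric gives a free module.*

Put $Q=\{q_e=0\}\subset V$, and let $\widehat C$ be $A^T(Q)$ modulo ambient classes. The argument leading to (6) gives $\widehat C=\operatorname{Sym}\mathfrak s^*\cdot[I]$, for any $T$-stable maximal isotropic subspace $I$.

The fibre $F=\{q_e=1\}$ is $S$-stable, so there is a restriction map
$$\rho:A^T(Q)\subset H^*_T(V,V\setminus Q)\longrightarrow H^*_S(V,F).$$
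Ambient classes are multiples of the pull-back under $q_e$ of the Thom class of $(\mathbf C,\mathbf C\setminus0)$. Since $H_S^*(\mathbf C,\{1\})=0$, the map $\rho$ kills them.

Because $n_e$ is even, $I^\perp=I$, and $F\to(V/I)\setminus0$ is an affine bundle. Hence $H^*_S(V,F)$ is free over $\operatorname{Sym}\mathfrak s^*$ on the Thom class of $V/I$, which is $\rho[I]$.

It follows that $\widehat C$ is free on $[I]$. Different choices of $I$ give non-zero multiples of the same generator. By (A2), $C^B([e])$ is the quotient of $\widehat C$ by the classes supported on $Q\setminus V^s$.

*STEP 3: the ideal $J$ is killed.*

Up to a positive factor, a non-zero dominant cocharacter is either $\lambda=h+\nu$ or $\lambda=\nu$, with $\nu$ central. Define $T$-stable isotropic subspaces of $V_{\lambda\geq 0}$ by
$$I_{h+\nu}=V_{h+\nu\ge0},\qquad I_\nu=V_{\nu>0}\oplus I' .$$
Here $I'$ is a sum of $T$-stable maximal isotropic subspaces of $V^S$ and of those $R_a\oplus R_a^*$ on which $\nu=0$.

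Enlarge $I_\lambda$, summand by summand, to a $T$-stable maximal isotropic subspace $I$. Then $[I_\lambda]$ equals $[I]$ times the product of the $S$-weights of $I/I_\lambda$.

* In $R_a\oplus R_a^*$ a maximal isotropic subspace has dimension $k_a+2$. The part of $I_\lambda$ has this dimension if $\lambda$ has a zero weight on $R_a$, and dimension $k_a+1$ otherwise. In the latter case the missing line has weight $\pm w_a$.
* In $V^S$ the part of $I_\nu$ is maximal. The part of $I_{h+\nu}$ falls short by $m/2$ lines of weight zero.

Hence, in $\widehat C$ and up to non-zero constants,
$$[I_\nu]=P_\nu^\infty[I],\qquad[I_{h+\nu}]=\begin{cases}P_\nu[I]&m=0,\\0&m>0.\end{cases}\tag{8}$$
The products are unchanged under $\nu\to-\nu$, so we may arrange $\langle\chi,\lambda\rangle\le0$. Then $I_\lambda$ contains no stable point, by (1). Therefore $J[I]$ vanishes in $C^B([e])$.

*STEP 4: nothing else is killed.*

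We use the instability stratification [3, 21]. The set $V\setminus V^{ss}$ is a finite disjoint union of strata, which can be removed one after the other as closed subsets. Each stratum is isomorphic, through the action map, to $G\times_{P(\lambda)}\Omega_\lambda$. Here $\lambda\ne0$ is dominant, $P(\lambda)$ is its parabolic subgroup, and $\Omega_\lambda\subset V_{\lambda\ge0}$ is the preimage of an open subset of $V^\lambda$. In particular the stabilizer of any point of $\Omega_\lambda$ lies in $P(\lambda)$.

By (A2) and (8), it suffices to prove the following claim for each stratum. *Every class on its intersection with $Q$ is the restriction of a polynomial combination of $[I_\lambda]$ and $0^!_q[G\cdot V_{\lambda\ge0}]$.* Both classes are supported on the closure of the stratum, and the second one is ambient.

If $\lambda=\nu$, the stratum is open in $V_{\nu\ge0}$. The form $q_e$ has even rank on this space, and $I_\nu$ is maximal isotropic in it. The claim follows from Lemma 2.

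If $\lambda=h+\nu$, then $P(\lambda)=B$. Let $N$ be the unipotent radical of $B$ and $w$ the Weyl element. The Bruhat decomposition splits the stratum into a closed piece $\Omega_\lambda$ and an open piece $N\times w\Omega_\lambda$.

The closed piece is open in $I_\lambda\subset Q$, so its classes are multiples of $[I_\lambda]$. Since $q_e$ is $N$-invariant, the open piece meets $Q$ in
$$N\times w\{v\in\Omega_\lambda:\ q_f(v)=0\}.$$
Apply Lemma 2 to $q_f$ on $V_{\lambda\ge0}$, with the isotropic subspace $V_{\lambda=2}$. Its orthogonal is $\{fv_0=0\}$, where $v_0$ is the component of $v$ in $V^\lambda$.

If $v\in\Omega_\lambda$, then also $v_0\in\Omega_\lambda$. The stabilizer of $v_0$ then lies in $B$, so $fv_0\neq0$. Thus the orthogonal misses $\Omega_\lambda$, and all classes on the open piece are multiples of its fundamental class. This is the restriction of $0^!_q[G\cdot V_{\lambda\ge0}]$, which proves the claim.

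It remains to decide when $J$ is the unit ideal. No $P^\infty_\nu$ equals 1, since otherwise $\nu$ would act trivially and $V^s$ would be empty. So $J=(1)$ exactly when $m=0$ and some $P_\nu=1$. This says that $h+\nu$ has a zero weight on every irreducible summand of $V$, which is condition (3).

Summarizing, we obtain the following.

**Theorem 2.** *Let $[G,G]$ have rank one and let $V^{ss}=V^s\ne\emptyset$. If $m$ is odd, $\kappa$ is surjective. If $m$ is even, there is an isomorphism of graded vector spaces*
$$H^*(\mathcal M)/\operatorname{im}\kappa\ \cong\ \operatorname{Sym}\mathfrak s^*/J ,$$
*where polynomials of degree $j$ are placed in degree $n_e-4+2j$. In particular, $\kappa$ is surjective if and only if the non-zero nilpotent orbit is not exceptional.*

Some examples are collected in Table I. Its first row agrees with the direct computation of Section 3. Its third row shows that the cokernel can be arbitrarily large for the gauge group $U(2)$. Its last row is a space of four real dimensions with a class in $H^2$ that no Fayet-Iliopoulos term produces.

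## 7. Extension to the case where the complex Fayet-Iliopoulos term is switched on

Let $\chi$ be regular and let $s\in\mathfrak g^*$ be central and non-zero. We adapt a standard deformation argument [15] to show that the cohomological results are unchanged. Consider the family
$$p:\widetilde{\mathcal M}=\big(\mu^{-1}(\mathbf Cs)\cap V^{ss}\big)/\!/G\longrightarrow\mathbf C,\qquad\mu=p\,s .$$
Its fibre $p^{-1}(1)$ is the hyperkähler quotient at level $(\chi,s)$.

The fibre of $\widetilde{\mathcal M}$ over the vertex of $V/\!/G$, which we call the core, lies in $p^{-1}(0)=\mathcal M$. The non-stable locus is closed and invariant under rescaling, so it would meet the core if it were non-empty. Hence it is empty, and $p$ is a submersion of orbifolds. Lemma 1 gives $H^*(\widetilde{\mathcal M})=H^*(\mathcal M)$.

Fix a compact neighbourhood of the core and a horizontal distribution for $p$. For small $\epsilon$, parallel transport along segments moves the part of this neighbourhood with $|p|<\epsilon$ into any chosen fibre $p^{-1}(t)$ with $|t|<\epsilon$. It fixes the points already in that fibre.

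Rescaling by a small $\tau>0$ brings any compact chain into this region and carries $p^{-1}(1)$ to $p^{-1}(\tau^2)$. So every cycle of $\widetilde{\mathcal M}$ is homologous to one in $p^{-1}(1)$. Likewise, a cycle of $p^{-1}(1)$ which bounds in $\widetilde{\mathcal M}$ already bounds in $p^{-1}(1)$.

The restriction $H^*(\widetilde{\mathcal M})\to H^*(p^{-1}(1))$ is therefore an isomorphism, and both Kirwan maps factor through $H^*(\widetilde{\mathcal M})$. Consequently the bounds on $\operatorname{coker}\kappa$ in Theorem 1, the formula of Theorem 2 and the counterexamples of Section 3 hold at the level $(\chi,s)$ for every $s$.

## 8. Tables

**TABLE I.** *Missing observables in theories with doublet hypermultiplets, for generic $\chi$.* The last column is the Poincaré polynomial of $\operatorname{coker}\kappa$. We take $k\geq0$ and $n\ge2$.

| Gauge group | Charges of the doublets | $\dim_{\mathbf C}\mathcal M$ | $J$ | Cokernel |
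|---|---|---|---|---|
| $SU(2)\times U(1)$ | $1$, and $k+1$ neutral | $4k$ | $(t)$ | $z^{2k}$ |
| $U(2)$ | $n$ of charge $1$ | $4n-8$ | $(1)$ | $0$ |
| $U(2)$ | $1,3,\dots,2n-1$ | $4n-8$ | $(t^{n-1})$ | $z^{2n-4}+z^{2n-2}+\dots+z^{4n-8}$ |
| $SU(2)\times U(1)^2$ | $(1,0),(0,1),(0,0)$ | $2$ | $(t_1,t_2)$ | $z^2$ |
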